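\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lms}{Lemma}[section]
\newtheorem{cors}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A quantitative Toms--Winter theorem]{A quantitative Toms--Winter theorem \\ for nuclear C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Toms--Winter theorem from radius of comparison zero to every radius.
For a simple, separable, unital, nuclear, and infinite-dimensional C$^*$-algebra $A$ with a trace,
four numbers coincide: the radius of comparison, the least size of a remainder outside of
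which $A$ is $\Z$-stable, the least size of a remainder outside of which $A$ has finite nuclear
dimension, and the least size of a stabilization after which $A \otimes \Z$ retracts onto $A$ in the
ultrapower. It follows that the existence and uniqueness theorems of the classification program
hold without $\Z$-stability, up to a direct summand whose size is at most the radius of comparison
and does not depend on the precision required. No assumption is made on the stable rank, on the
trace simplex, or on an inductive limit structure.
\end{abstract}

\maketitle

\section{Introduction}

Elliott's program classifies simple, separable, and nuclear C$^*$-algebras by $\mathrm{K}$-theory and
traces, provided that they satisfy the Universal Coefficient Theorem (UCT) and absorb the
Jiang--Su algebra $\Z$ (see \cite{CGSTW}). Toms showed in \cite{T1} that the second hypothesis
cannot be traded for more homotopy invariants: his counterexample is told apart from a
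classifiable algebra by the order on its Cuntz semigroup. In \cite{T2} he measured this kind of defect
by a number, the \emph{radius of comparison}. It is the infimum $\rc(A) \in [0,\infty]$ of those
$s>0$ for which
\[
d_\tau(a) + s < d_\tau(b) \ \text{ for all } \tau \in \T(A) \quad \Longrightarrow \quad a \precsim b,
\]
where $a$ and $b$ are positive matrices over $A$ and $d_\tau$ is the rank with respect to the
tracial state $\tau$.

The meaning of the value zero is now understood. Toms and Winter conjectured that, for simple,
separable, nuclear, and non-elementary algebras, strict comparison, $\Z$-stability, and finite
nuclear dimension are the same property. After work including \cite{R}, \cite{W}, \cite{MS}, and
\cite{CETWW}, the conjecture was settled in 2026 by OpenAI (\cite{O1}) and by Evington, Hua,
Schafhauser, Seth, Tikuisis, and White, the latter using a theorem of Thiel (\cite{EHSSTW}).
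Positive values have been interpreted for algebras with a special presentation. For crossed
products by minimal homeomorphisms (\cite{O2}), and for diagonal AH algebras and many further
crossed products (\cite{EN}), the radius of comparison is half the mean dimension. These results
leave open whether, for an abstract nuclear algebra, the number $\rc(A)$ says anything about the
other two regularity properties, or about the extent to which classification fails.

We show that it measures all of these exactly. Call a C$^*$-algebra \emph{admissible} if it is
simple, separable, unital, nuclear, and infinite-dimensional, and has a tracial state. For a positive
element $e$ of such an algebra put
\[
\size(e) = \inf \{ s > 0 \ : \ e \precsim b \text{ whenever } d_\tau(b) > s \text{ for all } \tau \in \T(A) \}.
\]
Order zero maps are always taken to be completely positive and contractive (c.p.c.).

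Our first result is the following.

\begin{theorem}
Let $A$ be admissible and let $0 \leq r < \infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\rc(A) \leq r$.
\item[(ii)] For every finite set $F \subseteq A$, every $\eps>0$, and every $n$, there is an order zero
map $\phi:\M_n \to A$ such that
\[
\|[\phi(y),x]\| \leq \eps \|y\| \ \ (x \in F,\ y \in \M_n), \qquad \size(1-\phi(1)) < r + \eps.
\]
\item[(iii)] Condition (iv) holds with $m=1$.
\item[(iv)] There is an $m$ with the following property. For every finite set $F \subseteq A$ and every
$\eps>0$ there are finite-dimensional C$^*$-algebras $D_0,\ldots,D_m$, c.p.c.\ maps $\psi_i:A \to D_i$,
order zero maps $\phi_i:D_i \to A$, and a c.p.c.\ map $\theta:A \to A$ such that
\[
\Big\| x - \sum_{i=0}^m \phi_i \psi_i(x) - \theta(x) \Big\| < \eps \ \ (x \in F), \qquad \size(\theta(1)) < r+\eps.
\]
\end{enumerate}
\end{theorem}

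At $r=0$, condition (ii) is a form of the tracial $\Z$-stability of Hirshberg and Orovitz, which
for admissible algebras is $\Z$-stability (\cite{HO}), and (iv) is a form of the finite tracial nuclear
dimension of Fu and Lin (\cite{FL}). That case is known. The content of the theorem is that the
equivalence persists for $r>0$, with no loss in the constant and whatever the number of colours.

Our second result concerns classification. The inclusion $A \to A \otimes \Z$ is a $\KK$-equivalence,
so it has an inverse once one allows a stabilizing summand. We determine how large that summand
must be. Let $A_\omega$ be the norm ultrapower of $A$. By an \emph{$r$-small module} we mean a
Hilbert $A_\omega$-module $E = \ell^2(\overline{eA_\omega})$, where $e \in A_\omega$ is positive and
satisfies $e \otimes 1_k \precsim b$ for every $k$ and every positive matrix $b$ over $A$ with
$d_\tau(b)>r$ for all $\tau$. Thus the Cuntz class of the whole of $E$ lies below every such $b$.

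\begin{theorem}
Let $A$ be admissible and let $0 \leq r < \infty$. Then $\rc(A) \leq r$ if and only if there are an
$r$-small module $E$ and unital $*$-homomorphisms
\[
\Pi:A \otimes \Z \to \LL(A_\omega \oplus E), \qquad \Theta:A \otimes \Z \to \LL(E)
\]
such that $\Pi(y) - 0 \oplus \Theta(y)$ is compact for every $y \in A \otimes \Z$, and
\[
\Pi(x \otimes 1) = x \oplus \Theta(x \otimes 1) \qquad (x \in A).
\]
\end{theorem}

Existence and uniqueness both fail for general admissible algebras (\cite{T1}), and uniqueness fails
already for maps out of $\mathrm{C}([0,1])$ (\cite{CT}). Theorem 1.2 bounds the failure. The total
invariant below is that of \cite{CGSTW}; it consists of total $\mathrm{K}$-theory, traces, and the
Hausdorffized algebraic $\mathrm{K}_1$-group, together with the natural maps between them.

\begin{cors}
Let $A$ be admissible with $\rc(A) = r < \infty$. There is an $r$-small module $E$ such that the following
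hold for every separable, unital, and nuclear C$^*$-algebra $C$ satisfying the UCT.
\begin{enumerate}
\item[(a)] If unital embeddings $\alpha,\beta:C \to A$ agree on the total invariant, then there is a unital
$*$-homomorphism $\theta:C \to \LL(E)$ such that $\alpha \oplus \theta$ and $\beta \oplus \theta$ are
approximately unitarily equivalent via unitaries in $1 + \K(A_\omega \oplus E)$.
\item[(b)] Given a unit-preserving morphism from the total invariant of $C$ to that of $A$ which takes traces
of $A$ to faithful traces of $C$, there are unital $*$-homomorphisms $\pi:C \to \LL(A_\omega \oplus E)$ and
$\theta:C \to \LL(E)$ such that $(\pi, 0 \oplus \theta)$ is a Cuntz pair inducing the given map
$\mathrm{K}_*(C) \to \mathrm{K}_*(A) \to \mathrm{K}_*(A_\omega)$, and the compression of $\pi$ to $A_\omega$
induces the given map on traces.
\end{enumerate}
\end{cors}

In the usual stable uniqueness theorems (see \cite{DE}) the added summand is infinite, or else
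its multiplicity depends on the tolerance. Here one module serves every domain and every tolerance.
Combining our theorems with \cite{O2} and \cite{EN} also gives new C$^*$-algebraic formulas for mean dimension.

\begin{cors}
Let $\mathbb{Z}^d$, $d \geq 1$, act freely and minimally on a compact metrizable space $X$. The conditions of
Theorems 1.1 and 1.2 hold for $\mathrm{C}(X) \rtimes \mathbb{Z}^d$ if and only if
$r \geq \frac{1}{2}\mathrm{mdim}(X,\mathbb{Z}^d)$.
\end{cors}

The obstacle in the proof is that an additive error $r$ says nothing about elements of rank
less than $r$, whereas central matrix algebras have to be built at arbitrarily small scales. We get
past it with a general position argument, which rests on the classical observation that a kernel divided
into $n$ pieces imposes $n^2$ equations. This produces real rank zero in the uniform tracial ultrapower.
We then use the theorem of \cite{O1} that real rank zero there implies uniform property $\Gamma$. The route
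through real rank zero has been taken under the hypothesis of stable rank one or of divisibility;
see \cite{V} and \cite{F}. Some hypothesis is needed, since Toms has found an example without uniform property
$\Gamma$ (see \cite[Section 1.5]{F}). Our passage from (iv) to a weak form of comparison adapts an argument of
Robert (\cite{Ro}), and the lifting along the trace-kernel ideal in Section 4 follows Schafhauser (\cite{S}).

Section 2 collects notation and the results that we quote. Theorem 1.1 is proved in Section 3, and
Theorem 1.2 and its corollary in Section 4. Section 5 contains an application and records what
our results leave open.

\section{Preliminaries}

Throughout, $A$ is admissible. Write $\M_\infty(A)^+$ for the positive elements of the matrix algebras
over $A$, and $a \precsim b$ if $v_k^* b v_k \to a$ for some matrices $v_k$. Traces are extended to
matrices without normalization, and normally to the bidual. For a rectangular matrix $x$ over $A^{**}$
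let $\rk_\tau(x)$ be the trace of its support projection. Thus $\rk_\tau(a) = d_\tau(a)$ for positive $a$.
Rank is subadditive, and the rank of a product is at most that of each factor. On matrices over $A$
the map $(\tau,x) \mapsto \rk_\tau(x)$ is lower semicontinuous. An inequality such as $d(a) < d(b)$ is
understood to hold at every $\tau \in \T(A)$. By compactness of $\T(A)$, if $d(b)>r$, then
$d((b-\delta)_+)>s$ for some $\delta>0$ and $s>r$.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] $a+b \precsim a \oplus b$. If $a \leq b + \eps$, then $(a-\eps)_+ \precsim b$. If $a \geq 0$ and
$\|x-a\|<\eps$, then $\rk_\tau(x) \geq d_\tau((a-\eps)_+)$.
\item[(F2)] If $a \precsim b$ and $\eps>0$, then there is $w \in \M_\infty(A)^+$ with
$(a-\eps)_+ \oplus w \precsim b \precsim a \oplus w$ (\cite[Section 7]{RW}).
\item[(F3)] If $b \neq 0$ and $k \geq 1$, then $c \otimes 1_k \precsim b$ for some $c \neq 0$ (Glimm's lemma).
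\item[(F4)] Let $a$ and $c$ be positive matrices over a unital nuclear C$^*$-algebra, with $c$ full and
$d(a)<d(c)$. For every $\eps>0$ there is an $n$ with $(a-\eps)_+ \otimes 1_n \precsim c \otimes 1_n$
(see \cite[Lemma 2.4]{F}; quasitraces are traces here by Haagerup's theorem).
\item[(F5)] Order zero maps preserve $\precsim$ and admit a functional calculus (\cite{WZ}). Those with
finite-dimensional domain lift from quotients, and those into an inductive limit can be approximated by
order zero maps into a finite stage, since cones over finite-dimensional algebras are projective (\cite{Lo}).
\end{enumerate}

Fix a free ultrafilter $\omega$ on $\mathbb{N}$. Let $J \subseteq A_\omega$ be the ideal of sequences $(x_j)$ with
$\lim_\omega \max_\tau \tau(x_j^* x_j) = 0$, and put $A^\omega = A_\omega/J$. This is also the uniform tracial
ultrapower of the uniform tracial completion of $A$. The map
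$A_\omega \cap A' \to A^\omega \cap A'$ is onto (\cite[Section 4]{KR}). The deepest result that we quote is:
\begin{enumerate}
\item[(F6)] If $A^\omega$ has real rank zero, then $A$ has uniform property $\Gamma$ (\cite[Theorem 1.1]{O1}),
and hence is \emph{uniformly McDuff}: every $\M_n$ embeds unitally in $A^\omega \cap A'$
(\cite[Theorem 4.6]{CETW}).
\end{enumerate}

A Cuntz comparison between matrices over $A$ holds in $A$ as soon as it holds in $A_\omega$. The next
lemma produces comparisons in $A_\omega$.

\begin{lms}
Let $x=(x_j)$ and $y=(y_j)$ belong to $\M_\infty(A_\omega)^+$.
\begin{enumerate}
\item[(a)] If there is $\delta>0$ with $x_j \precsim (y_j-\delta)_+$ for $\omega$-almost all $j$, then $x \precsim y$.
\item[(b)] Suppose that $\rc(A) \leq r$, that $x$ has entries in $J$, and that $y$ is congruent modulo $J$ to some
$b \in \M_\infty(A)^+$ with $d(b)>r$. Then $x \precsim y$.
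\end{enumerate}
\end{lms}

\begin{proof}
(a) Given $\eps>0$, choose $v_j$ with $v_j^* v_j = (x_j-\eps)_+$ and with $v_j v_j^*$ in the hereditary subalgebra
generated by $(y_j-\delta)_+$. The sequence $v=(v_j)$ is bounded, and $v^* y v \geq \delta (x-\eps)_+$.

(b) There are $s>r$, $\delta>0$, and a continuous $g:[0,\infty) \to [0,1]$ vanishing on $[0,\delta]$ such that
$\min_\tau \tau(g(b))>s$. Since $g(y)$ is congruent to $g(b)$, we have $d((y_j-\delta)_+)>s$ for $\omega$-almost all
$j$. For each $\eps>0$ the ranks of $(x_j-\eps)_+$ tend to zero uniformly along $\omega$. Hence
$(x_j-\eps)_+ \precsim (y_j-\delta)_+$ for $\omega$-almost all $j$, and (a) applies.
\end{proof}

\section{The proof of Theorem 1.1}

All of the conditions in our theorems will be shown to imply the following weak one.
\begin{enumerate}
\item[$(\mathrm{C}_r)$] There is an $N_0$ such that $a \precsim (c \otimes 1_{N_0}) \oplus b$ whenever $a \in A^+$ and
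$b,c \in \M_\infty(A)^+$ satisfy $d(a)<d(c)$ and $d(b)>r$.
\end{enumerate}
Note that $a$ is required to lie in $A$ itself. If $\rc(A) \leq r$, then $(\mathrm{C}_r)$ holds with $N_0=1$.
Most of this section is devoted to the converse. Taking $a=1$ in $(\mathrm{C}_r)$, we obtain an integer $N$ such that
\begin{equation}\label{H}
d(b)>1 \quad \Longrightarrow \quad 1 \precsim b \otimes 1_N.
\end{equation}
The first two lemmas use only \eqref{H}. We begin by showing that a long enough column can be given
large rank by a small perturbation within a prescribed corner.

\begin{lms}
Assume \eqref{H}. Let $f \in A$ be a positive contraction, let $w \in \M_\infty(A)^+$, and let $M>N$ be an
integer such that
\begin{equation}\label{long}
(M-N)\, d(f) + d(w) > 1.
\end{equation}
For every column $X \in A^{NM}$ and every $t>0$ there is a column $Y \in (fAf)^{NM}$ with $\|Y\| \leq t$ and
\[
\rk_\tau(X+Y) \geq \tau(f) - t - N d_\tau(w) \qquad (\tau \in \T(A)).
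\]
\end{lms}

\begin{proof}
Split $X$ into columns $X_1,\ldots,X_N \in A^M$, and choose $\lambda>N^2/t^6$. In $\M_M(A)$ put
\[
Q = \sum_{i=1}^N X_i f^2 X_i^*, \quad G = f \otimes 1_M, \quad c = (G^2 - \lambda GQG)_+, \quad R = Gc^{1/2}.
\]
We have $d(Q) \leq N d(f)$ and $G^2 \leq c + \lambda GQG$, so that $d(c) \geq (M-N)d(f)$. Moreover,
\[
R^*R - \lambda R^* Q R = c^{1/2}(G^2 - \lambda GQG)c^{1/2} = c^2.
\]
Consequently $d(R^*R) \geq d(c)$ and $R^*QR \leq \lambda^{-1}R^*R$.

By \eqref{long} and \eqref{H}, $1 \precsim (R^*R \oplus w) \otimes 1_N$. There are therefore columns $V_i$ and $V_i'$ with
\[
\sum_{i=1}^N V_i^* R^* R V_i + W = 1, \qquad \text{where } W = \sum_{i=1}^N V_i'^* w V_i'.
\]
Let $S_i = RV_i$, and let $S \in A^{NM}$ be the column formed from the $S_i$. Then $S^*S = 1-W$, the entries of $S$ lie in $fA$, and
\[
\|S_i^* X_i f\|^2 \leq \|S_i^* Q S_i\| \leq \lambda^{-1}.
\]
Hence $\|S^*Xf\|<t^3$. Put $Y = tSf$. Then
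\[
S^*(X+Y)f + tWf^2 = tf^2 + S^*Xf.
\]
By (F1) the right-hand side has rank at least $d_\tau((f-t)_+) \geq \tau(f)-t$. The left-hand side has rank at most
$\rk_\tau(X+Y) + N d_\tau(w)$.
\end{proof}

\begin{lms}
Assume \eqref{H}. For every self-adjoint $x \in A$ and every $\eps>0$ there is a self-adjoint $y \in A$ with
$\|x-y\|<\eps$ and $\rk_\tau(y)>1-\eps$ for all $\tau$. Moreover, $A$ is uniformly McDuff.
\end{lms}

\begin{proof}
We may assume that $\eps<1$. Write $\nu_\tau(x) = 1 - \rk_\tau(x)$. Choose integers $L>8/\eps$ and $p \geq 2$ with
$(p^2-1)\eps>4p$, and put $n=Np$ and $M=Np^2$. Thus
\[
NM = n^2, \qquad (M-N)\frac{\eps}{4n} > 1.
\]
Now choose $0<\eta<1/3$ so small that
\begin{equation}\label{eta}
\frac{\eps-\eta}{2n} - \eta - \frac{12NL\eta}{\eps} > 2n^2\eta.
\end{equation}
These constants do not depend on $x$. We claim that if $\kappa = \max_\tau \nu_\tau(x)$ is at least $\eps$, then there are
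self-adjoint elements $y$, arbitrarily close to $x$, with $\nu_\tau(y)<\kappa-\eta/2$ for all $\tau$. At most $2/\eta$
applications of the claim give the first assertion.

By upper semicontinuity and compactness, there is $\delta>0$ such that the spectral projection
$P = \chi_{(-\delta,\delta)}(x) \in A^{**}$ satisfies
\[
\tau(P) < \kappa+\eta \qquad (\tau \in \T(A)).
\]
Let $H$ be the hereditary subalgebra of $A$ supported by $P$. If $y \in x+H$ is self-adjoint, then $y$ commutes with $P$,
and $(1-P)y = (1-P)x$ is invertible in its corner. Therefore
\begin{equation}\label{null}
\nu_\tau(y) = \tau(P) - \rk_\tau(PyP).
\end{equation}

Let $U_0$ be the open set of traces with $\nu_\tau(x)<\kappa-\eta/2$, and consider a trace $\sigma \notin U_0$.
Then $\sigma(P) \geq \kappa-\eta/2$. Since $A$ has no finite-dimensional representations, the weak closure of $H$ in the
GNS representation of $\sigma$ is of type $\mathrm{II}_1$, and contains $\M_{2n}$ unitally. By the Kaplansky density
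theorem for order zero maps (\cite[Lemma 1.1]{HKW}) there is an order zero map $\phi:\M_{2n} \to H$ with
$\sigma(\phi(1))>\kappa-\eta$. Let $t_0>0$ be small, let $g(t) = \min(t/t_0,1)$, and put
\[
f = (\phi(e_{11})-t_0)_+, \qquad v_i = g(\phi)(e_{i1}) \quad (1 \leq i \leq 2n).
\]
The $v_i$ are contractions in $H$ with $v_i^*v_j=0$ for $i \neq j$ and $v_i^*v_i f = f$. We have
$2n\tau(f) \leq \tau(P) < \kappa+\eta$ for every $\tau$, and, if $t_0$ is small enough, $\sigma$ belongs to the open set
\[
U_\sigma = \{ \tau \ : \ 2n\tau(f) > \kappa-\eta \}.
\]

We next find a $w$ which satisfies \eqref{long} everywhere and has small rank on $U_\sigma$. The function
$\tau \mapsto \kappa+2\eta-2n\tau(f)$ takes its values in $[\eta,2-\eta]$. The distance from a self-adjoint element to the
space of self-adjoint elements annihilated by all traces is the maximum modulus of its traces (\cite{CP}). Hence there is
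$a \in A$ with
\[
0 \leq a \leq 2, \qquad \tau(a) = \kappa+2\eta-2n\tau(f) \quad (\tau \in \T(A)).
\]
Put $w = (a-\eps/4)_+ \otimes 1_L$. If $2n\tau(f) \leq \eps/2$, then $\tau(a) \geq \eps/2$, and so $d_\tau(w) \geq L\eps/8>1$.
Otherwise $(M-N)d_\tau(f) \geq (M-N)\eps/(4n)>1$. This proves \eqref{long}. For $\tau \in U_\sigma$ we have $\tau(a)<3\eta$,
whence $d_\tau(w) \leq 12L\eta/\eps$.

Let $y \in x+H$ be self-adjoint and let $0<t \leq \eta$. Apply Lemma 3.1 to the column $X$ whose $n^2=NM$ entries are
$v_i^* y v_j$, $1 \leq i \leq n < j \leq 2n$. Denote the entries of the resulting column $Y$ by $z_{ij} \in fAf$, and set
\[
y' = y + \sum_{i \leq n < j} \big( v_i z_{ij} v_j^* + v_j z_{ij}^* v_i^* \big).
\]
Then $y' \in x+H$ is self-adjoint, $\|y'-y\| \leq 2n^2t$, and the entries of $X+Y$ are the elements $v_i^* y' v_j$.
Each of these has rank at most $\rk_\tau(Py'P)$. For $\tau \in U_\sigma$, \eqref{eta} now gives
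\[
n^2\, \rk_\tau(Py'P) \geq \rk_\tau(X+Y) \geq \tau(f) - t - Nd_\tau(w) > 2n^2\eta.
\]
By \eqref{null}, $\nu_\tau(y')<\kappa-\eta$ on $U_\sigma$. Observe that $U_\sigma$ depends on neither $y$ nor $t$.

Cover $\T(A)$ by compact sets $K_0 \subseteq U_0$ and $K_i \subseteq U_{\sigma_i}$, $1 \leq i \leq q$. For each $i$ the condition
\[
\nu_\tau(y)<\kappa-\eta/2 \qquad (\tau \in K_i)
\]
is open in $y$. It holds at $y=x$ when $i=0$. When $i \geq 1$ we have just shown that it is dense among the self-adjoint
elements of $x+H$. So there are $y$ arbitrarily close to $x$ which satisfy it for every $i$, and the claim is proved.

Finally, let $x=(x_j) \in A^\omega$ be self-adjoint. By the first assertion we may choose the $x_j$ self-adjoint with
$\nu_\tau(x_j)<1/j$ for all $\tau$. As above, there are $\delta_j>0$ with $\tau(\chi_{(-\delta_j,\delta_j)}(x_j))<1/j$ for all $\tau$.
Let $g_j(t) = t/\max(|t|,\delta_j)$. Then $u=(g_j(x_j))$ is a self-adjoint unitary in $A^\omega$ which commutes with $x$, and
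$ux \geq 0$. Thus $x+tu = u(ux+t)$ is invertible for each $t>0$. It follows that $A^\omega$ has real rank zero, and (F6) applies.
\end{proof}

We can now remove both the multiplicity $N_0$ and the restriction on $a$ from $(\mathrm{C}_r)$, without changing $r$.

\begin{lms}
If $(\mathrm{C}_r)$ holds, then $\rc(A) \leq r$.
\end{lms}

\begin{proof}
We first show that, for $z \in \M_l(A)^+$,
\begin{equation}\label{matrix}
d(z)<d(c) \ \text{ and } \ d(w)>r \quad \Longrightarrow \quad z \precsim (c \otimes 1_{N_0 l}) \oplus w.
\end{equation}
The diagonal entries $z_1,\ldots,z_l$ of $z$ satisfy $d(z_i) \leq d(z)$ and $z \precsim z_1 \oplus \cdots \oplus z_l$. Fix
$\eps>0$ and put $w_0=w$. Given $w_{i-1}$ with $d(w_{i-1})>r$, use $(\mathrm{C}_r)$ and (F2) to find $w_i$ with
\[
(z_i-\eps)_+ \oplus w_i \precsim (c \otimes 1_{N_0}) \oplus w_{i-1} \precsim z_i \oplus w_i.
\]
The second comparison gives $d(w_i) \geq d(w_{i-1})>r$, so the construction continues. The first comparisons together give
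$\bigoplus_i (z_i-\eps)_+ \precsim (c \otimes 1_{N_0 l}) \oplus w$, and \eqref{matrix} follows.

Now let $a,b \in \M_l(A)^+$ satisfy $d(a)+s<d(b)$ for some $s>r$, and fix $s' \in (r,s)$. By (F3) there is $c_0 \neq 0$ with
$c_0 \otimes 1_{N_0 l} \precsim b$ and $N_0 l\, d(c_0)<s-s'$. By (F2) there are a non-zero cut-down $c$ of $c_0$ and an element $b'$ with
\[
(c \otimes 1_{N_0 l}) \oplus b' \precsim b, \qquad d(a)+s'<d(b').
\]
Since $A$ is simple, $\min_\tau d_\tau(c)>0$.

Let $\eps>0$ and $a'=(a-\eps)_+$. By (F4), $a' \otimes 1_n \precsim b' \otimes 1_n$ for some $n$. By Lemma 3.2 the map
$A \to A^\omega$ extends to a $*$-homomorphism on $A \otimes \M_n$, and so $a' \precsim b'$ in $A^\omega$. We may therefore choose a
matrix $v$ over $A$ such that, with $u=v^*b'v$, the number $\max_\tau \tau(|u-a'|)$ is as small as we please. In particular we may arrange that
\[
z = (|u-a'|-\eps)_+ \in \M_l(A)^+ \quad \text{satisfies} \quad d(z)<d(c), \quad d(z)<s'-r.
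\]
We have $u \leq a'+z+\eps$ and $a' \leq (u-2\eps)_+ + z + 3\eps$. By (F1),
\[
(u-\eps)_+ \precsim a' \oplus z, \qquad (a-4\eps)_+ \precsim (u-2\eps)_+ \oplus z.
\]
As $(u-\eps)_+ \precsim b'$, (F2) provides $w$ with $(u-2\eps)_+ \oplus w \precsim b' \precsim (u-\eps)_+ \oplus w$. Then
\[
d(w) \geq d(b')-d(a)-d(z)>r,
\]
and \eqref{matrix} yields
\[
(a-4\eps)_+ \precsim (u-2\eps)_+ \oplus w \oplus (c \otimes 1_{N_0 l}) \precsim b' \oplus (c \otimes 1_{N_0 l}) \precsim b.
\]
Since $\eps$ was arbitrary, $a \precsim b$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
(i) $\Rightarrow$ (ii). Condition $(\mathrm{C}_r)$ holds, so $A$ is uniformly McDuff by Lemma 3.2. Lift a unital embedding
$\M_n \to A^\omega \cap A'$ first to an order zero map into $A_\omega \cap A'$, and then to order zero maps $\phi_j:\M_n \to A$.
Let $g(t)=\min(2t,1)$. The order zero maps $g(\phi_j)$ are again asymptotically central along $\omega$, and
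\[
d_\tau(1-g(\phi_j)(1)) \leq 2\tau(1-\phi_j(1)),
\]
which tends to zero along $\omega$ uniformly in $\tau$. Since $\size(e) \leq \rc(A) + \sup_\tau d_\tau(e)$ for every $e$, a suitable
$g(\phi_j)$ satisfies (ii).

(ii) $\Rightarrow$ (iii). Let $\mathcal{Q}$ be the universal UHF algebra. The $\Z$-stable algebra $A \otimes \mathcal{Q}$ has nuclear
dimension at most one (\cite{CETWW}). Given $F$ and $\eps$, there are therefore, by (F5), an integer $n$, c.p.c.\ maps
$\psi_i:A \to D_i$ into finite-dimensional algebras, and order zero maps $\gamma_i:D_i \to A \otimes \M_n$, $i=0,1$, such that
\[
\| x \otimes 1_n - \gamma_0\psi_0(x) - \gamma_1\psi_1(x) \| < \eps \qquad (x \in F).
\]
By (ii) there are order zero maps $\phi_j:\M_n \to A$ which induce a map $\phi:\M_n \to A_\omega \cap A'$ and for which
$e_j = 1-\phi_j(1)$ has size less than $r+\eps$. The formula $\Lambda(x \otimes y) = x\phi(y)$ defines an order zero map
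$A \otimes \M_n \to A_\omega$. With $e=(e_j)$ we have
\[
x = \Lambda(x \otimes 1_n) + e^{1/2}xe^{1/2} \qquad (x \in A).
\]
Lift $\Lambda\gamma_0$ and $\Lambda\gamma_1$ to sequences of order zero maps into $A$. For $\omega$-almost all $j$, their $j$th terms,
together with $\psi_0$, $\psi_1$, and $\theta(x)=e_j^{1/2}xe_j^{1/2}$, satisfy (iii).

(iii) $\Rightarrow$ (iv) is trivial.

(iv) $\Rightarrow$ (i). By Lemma 3.3 it suffices to prove $(\mathrm{C}_r)$ with $N_0=m+1$. Apply (iv) with $\eps=1/j$ to an increasing
sequence of finite sets with dense union, obtaining $D_{i,j}$, $\psi_{i,j}$, $\phi_{i,j}$, and $\theta_j$. The completely positive maps
$\Phi_i = (\phi_{i,j}\psi_{i,j})_j$ and $\Phi = (\theta_j)_j$ from $A$ to $A_\omega$ add up to the inclusion. By Arveson's Radon--Nikodym
theorem (\cite[Theorem 1.4.2]{Ar}), the elements $h_i=\Phi_i(1)$ and $h=\Phi(1)$ commute with $A$, and $\Phi_i(x)=h_ix$ and $\Phi(x)=hx$.
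In particular $\Phi_i$ is an order zero map into the ultraproduct of the algebras $C_{i,j} = \mathrm{C}^*(\phi_{i,j}(D_{i,j}))$.

Let $a$, $b$, and $c$ be as in $(\mathrm{C}_r)$, and let $a'=(a-\eps)_+$ for some $\eps>0$. By (F4) and (F5) there is an $n$ such that
$\Phi_i(a') \otimes 1_n \precsim \Phi_i(c) \otimes 1_n$ in that ultraproduct. Fix $i$ and put $x_j = \phi_{i,j}\psi_{i,j}(a')$ and
$y_j = \phi_{i,j}\psi_{i,j}(c)$. For every $t>0$ there is $\delta>0$ such that
\[
(x_j-t)_+ \otimes 1_n \precsim (y_j-\delta)_+ \otimes 1_n \quad \text{over } C_{i,j}
\]
for $\omega$-almost all $j$. Each $C_{i,j}$ is a finite direct sum of algebras $\mathrm{C}_0(Y) \otimes \M_k$ with $Y$ closed in $(0,1]$.
In such an algebra Cuntz comparison is decided by pointwise rank, so the factor $1_n$ may be cancelled. Lemma 2.1(a) now gives
$h_ia' \precsim h_ic \precsim c$ in $A_\omega$.

Choose $\delta>0$ and $s>r$ with $d((b-\delta)_+)>s$. Then $\theta_j(1) \precsim (b-\delta)_+$ for large $j$, and so $h \precsim b$ by
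Lemma 2.1(a). Therefore
\[
a' = \sum_{i=0}^m h_ia' + ha' \precsim (c \otimes 1_{m+1}) \oplus b
\]
in $A_\omega$, and hence in $A$. Letting $\eps$ tend to zero, we obtain $(\mathrm{C}_r)$.
\end{proof}

\section{The proof of Theorem 1.2}

We need a unital form of the fact that a unital extension of $\Z$ is stably split. For $\KK$-theory and extensions we refer to \cite{Bl}.

\begin{lms}
Let $B$ be a separable unital C$^*$-algebra, let $I$ be an ideal with $B/I = \Z$, and regard $\mathcal{H} = \ell^2(I)$ as a Hilbert $B$-module.
There are unital $*$-homomorphisms $\Pi_1:\Z \to \LL(B \oplus \mathcal{H})$ and $\Theta_1:\Z \to \LL(\mathcal{H})$ such that
$\Pi_1(z) - 0 \oplus \Theta_1(z)$ is compact for every $z \in \Z$.
\end{lms}

\begin{proof}
We may assume that $I \neq 0$. Put $\mathcal{I} = \K(I \oplus \mathcal{H})$, and let $\mu:B \to \LL(I)$ be left multiplication. Say that
$*$-homomorphisms $\Pi_0:\Z \to \LL(I \oplus \mathcal{H})$ and $\Theta_0:\Z \to \LL(\mathcal{H})$ form a \emph{splitting pair} if
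\[
\Pi_0(z) - \mu(b) \oplus \Theta_0(z) \in \mathcal{I} \qquad \text{whenever } b \in B \text{ lifts } z.
\]
The unital inclusion $\mathbb{C} \to \Z$ is a $\KK$-equivalence (\cite{JS}). The class of $B$ in $\mathrm{Ext}(\Z,I) = \KK^1(\Z,I)$ restricts
to zero on $\mathbb{C}$, since the unit lifts. It is therefore zero, which means that a splitting pair exists.

Since $\mathcal{H} \oplus \mathcal{H} \cong \mathcal{H}$, we may add to a splitting pair any Cuntz pair of representations of $\Z$ on $\mathcal{H}$.
We may also conjugate $\Pi_0$ by a unitary in $1+\mathcal{I}$. The projections $p = \Pi_0(1)$ and $q = 1 \oplus \Theta_0(1)$ differ by an
element of $\mathcal{I}$, and so define a class in $\KK(\mathbb{C},I)$. The map $\KK(\Z,I) \to \KK(\mathbb{C},I)$ is onto, so after adding a
Cuntz pair we may assume that this class vanishes.

By the stable uniqueness theorem of \cite{DE}, applied to the algebra $\mathbb{C}$, the projections
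$p \oplus 1_{\mathcal{H}} \oplus 0_{\mathcal{H}}$ and $q \oplus 1_{\mathcal{H}} \oplus 0_{\mathcal{H}}$ are then approximately conjugate by unitaries
which are compact perturbations of the identity. Two close projections with compact difference are conjugate by such a unitary, so the
conjugacy can be made exact. Let $\rho$ be a unital representation of $\Z$ on $\mathcal{H}$. Adding the pair $(\rho \oplus 0, \rho \oplus 0)$
and conjugating, we arrange that $p=q$.

Now restrict to the range of $q$. The module $\Theta_0(1)\mathcal{H}$ is countably generated and has $\mathcal{H}$ as a direct summand, so it is
isomorphic to $\mathcal{H}$ by Kasparov's stabilization theorem. We obtain a splitting pair in which both maps are unital.

Finally, view $\mathcal{I}$ as an ideal of $\LL(B \oplus \mathcal{H})$ contained in the compact operators. Put $\Theta_1=\Theta_0$ and
\[
\Pi_1(z) = b \oplus \Theta_0(z) + \big( \Pi_0(z) - \mu(b) \oplus \Theta_0(z) \big),
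\]
where $b$ is any lift of $z$. This operator acts as $\Pi_0(z)$ on the submodule $I \oplus \mathcal{H}$, and as $z$ on the quotient module $B/I$.
An adjointable operator on $B \oplus \mathcal{H}$ is determined by these two actions. Hence $\Pi_1$ is a well-defined unital $*$-homomorphism,
and its difference from $0 \oplus \Theta_1$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Suppose that $\rc(A) \leq r$. Then $A$ is uniformly McDuff by Lemma 3.2. By reindexing, $\M_2$ embeds unitally in the commutant of any
separable subset of $A^\omega$. So the CAR algebra, and with it $\Z$, embeds unitally in $A^\omega \cap A'$. Let $\sigma$ be such an embedding of
$\Z$. Choose a separable unital subalgebra $B \subseteq A_\omega \cap A'$ whose image in $A^\omega$ is $\sigma(\Z)$. Put $I = B \cap J$, let $e$ be a
strictly positive element of $I$, and take $\Pi_1$ and $\Theta_1$ from Lemma 4.1. Then
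\[
(B \oplus \mathcal{H}) \otimes_B A_\omega = A_\omega \oplus E, \qquad E = \ell^2(\overline{eA_\omega}).
\]
The module $E$ is $r$-small by Lemma 2.1(b).

Since $A$ commutes with $B$, each $x \in A$ acts on these interior tensor products as $1 \otimes x$. This action commutes with the operators
$\Pi_1(z) \otimes 1$ and $\Theta_1(z) \otimes 1$. We obtain unital $*$-homomorphisms of $A \otimes \Z$ by setting
\[
\Pi(x \otimes z) = (\Pi_1(z) \otimes 1)(1 \otimes x), \qquad \Theta(x \otimes z) = (\Theta_1(z) \otimes 1)(1 \otimes x).
\]
They satisfy $\Pi(x \otimes 1) = x \oplus \Theta(x \otimes 1)$. The algebra $B$ acts on the module $A_\omega$ by compact operators, so $T \otimes 1$ is
compact whenever $T$ is. Hence $\Pi - 0 \oplus \Theta$ takes compact values.

Conversely, suppose that $E = \ell^2(\overline{eA_\omega})$, $\Pi$, and $\Theta$ are given. We verify $(\mathrm{C}_r)$ with $N_0=1$. Let $a \in A^+$ and
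$c \in \M_l(A)^+$ satisfy $d(a)<d(c)$, let $d(b)>r$, and let $\eps>0$. The algebra $A \otimes \Z$ has strict comparison (\cite{R}), so there is a
column $v \in (A \otimes \Z)^l$ with $\|v^*(c \otimes 1)v - a \otimes 1\|<\eps$. Apply $\Pi(v)$ to the vector $(1,0) \in A_\omega \oplus E$, and
call the result $(\xi,\zeta) \in A_\omega^l \oplus E^l$. Then
\[
\| a - \xi^* c\, \xi - x \| < \eps, \qquad \text{where } x = \langle \zeta, \Theta(c \otimes 1)\zeta \rangle.
\]
The positive element $x$ lies in the ideal generated by $e$, so $(x-\eps)_+ \precsim e \otimes 1_k \precsim b$ for some $k$. By (F1),
$(a-2\eps)_+ \precsim c \oplus b$ in $A_\omega$, and hence in $A$. This proves $(\mathrm{C}_r)$, and $\rc(A) \leq r$ by Lemma 3.3.
\end{proof}

\begin{proof}[Proof of Corollary 1.1]
We use the classification of embeddings in \cite[Theorem B]{CGSTW}: unital embeddings of $C$ into a simple, separable, unital, nuclear, and
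$\Z$-stable algebra correspond, up to approximate unitary equivalence, to the unit-preserving morphisms of the total invariant which take traces
to faithful traces. Let $E$, $\Pi$, and $\Theta$ be as constructed above.

(a) There are unitaries $u_j \in A \otimes \Z$ with $u_j(\alpha(x) \otimes 1)u_j^* \to \beta(x) \otimes 1$ for $x \in C$. Put
\[
\theta(x) = \Theta(\alpha(x) \otimes 1), \qquad U_j = (1 \oplus \Theta(u_j))^*\, \Pi(u_j).
\]
Each $U_j$ is a unitary in $1+\K(A_\omega \oplus E)$. Conjugation by $\Pi(u_j)$ carries $\alpha(x) \oplus \theta(x)$ asymptotically to
$\beta(x) \oplus \Theta(\beta(x) \otimes 1)$. Conjugation by $(1 \oplus \Theta(u_j))^*$ carries the latter asymptotically to $\beta(x) \oplus \theta(x)$.

(b) Compose the given morphism with the one induced by $A \to A \otimes \Z$, and realize the result by a unital embedding $\gamma:C \to A \otimes \Z$.
Put $\pi=\Pi\gamma$ and $\theta=\Theta\gamma$. The restriction of the Cuntz pair $(\Pi, 0 \oplus \Theta)$ to $A$ is the sum of the inclusion
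$A \to A_\omega$ and a degenerate pair. This gives the statement on $\mathrm{K}$-theory. Modulo $J$, the compression of $\Pi$ to $A_\omega$ is the
$*$-homomorphism $x \otimes z \mapsto x\sigma(z)$. It pulls the trace on $A^\omega$ induced by $\tau \in \T(A)$ back to the unique trace on
$A \otimes \Z$ extending $\tau$. This gives the statement on traces.
\end{proof}

\section{Some remarks on the radius of comparison}

The radius of comparison was modelled on the ratio of dimension to matrix size in a homogeneous algebra. That ratio grows when one tensors
with $\mathrm{C}(X)$. The proofs above show that in an admissible algebra of finite radius the whole of the defect is carried by tracially small
elements, and these can be chosen independently of any commutative coefficients. So the radius does not grow.

\begin{lms}
If $A$ is admissible, then $\rc(\mathrm{C}(X) \otimes A) = \rc(A)$ for every non-empty compact Hausdorff space $X$.
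\end{lms}

\begin{proof}
Evaluation at a point shows that $\rc(A) \leq \rc(\mathrm{C}(X) \otimes A)$. For the converse we may assume that $r=\rc(A)$ is finite. Let
$a,b \in \M_l(\mathrm{C}(X) \otimes A)^+$ satisfy $d(a)+s<d(b)$ with $s>r$. Then $b$ is nowhere zero, and so is full.

Choose a fraction $k/n \in (r,s)$. Since $A$ is uniformly McDuff, there is an order zero map $\phi:\M_n \to A$ with $\tau(\phi(1))$ so close to $1$,
uniformly in $\tau$, that $b_0 = \phi(e_{11}) \otimes 1_k$ satisfies $r<d(b_0)<s$. Let $\eps>0$ be small enough that $b_1=(b_0-\eps)_+$ has
$d(b_1)>r$, and put $a'=(a-\eps)_+$. By (F4) there is an $m$ with
\[
(a' \oplus b_1) \otimes 1_m \precsim b \otimes 1_m.
\]
Take an order zero map $\psi:\M_m \to A_\omega \cap A'$ such that $h=\psi(1)$ is congruent to $1$ modulo $J$. Applying the order zero map
$x \otimes y \mapsto x\psi(y)$, we get $ha' \oplus hb_1 \precsim b$ over $\mathrm{C}(X) \otimes A_\omega$. By Lemma 2.1(b),
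$(1-h) \otimes 1_l \precsim hb_1$. Hence
\[
a' \precsim ha' \oplus \big( (1-h) \otimes 1_l \big) \precsim b.
\]
This comparison passes to $(\mathrm{C}(X) \otimes A)_\omega$, and thus holds over $\mathrm{C}(X) \otimes A$.
\end{proof}

Another consequence is that the radius is determined to within one by the behaviour of the unit. Taking $\phi=0$ in Theorem 1.1(ii), we find that
\[
\rc(A) \leq \size(1) \leq \rc(A)+1.
\]

We close with the limits of these results. They do not give an isomorphism theorem at positive radius. The summand $E$ cannot be cancelled in
general, as the examples of \cite{CT} show, and Moradi's simple AH algebra which is not isomorphic to its opposite (\cite{Mo}) shows that adding the
whole Cuntz semigroup to the Elliott invariant does not classify admissible algebras. The constant is optimal in Theorems 1.1 and 1.2, but
Corollary 1.1 is only an upper bound for any particular pair of maps. We say nothing about whether the UCT is automatic. Nor do we decide whether
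the radius of comparison is half the mean dimension for free minimal actions of every amenable group, although the upper bound in that conjecture
may now be proved in any of the forms (ii), (iv), or $(\mathrm{C}_r)$, with an arbitrary multiplicative loss in the last two.

The examples of \cite{T1} established that classification needs a regularity hypothesis. The theorems above show that the three usual forms of
this hypothesis fail by the same amount, and that this amount also bounds the failure of the classification of maps.

\begin{thebibliography}{99}

\bibitem{Ar} W. Arveson, \emph{Subalgebras of C$^*$-algebras}, Acta Math. \textbf{123} (1969).

\bibitem{Bl} B. Blackadar, \emph{K-Theory for Operator Algebras}, second edition, Cambridge University Press, 1998.

\bibitem{CT} A. Cano and A. S. Toms, \emph{New structure for Villadsen algebras of the first type}, arXiv:2610.38142.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis, and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.

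\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis, and S. White, \emph{Uniform property $\Gamma$}, Int. Math. Res. Not. (2022).

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White, and W. Winter, \emph{Nuclear dimension of simple C$^*$-algebras}, Invent. Math. \textbf{224} (2021).

\bibitem{CP} J. Cuntz and G. K. Pedersen, \emph{Equivalence and traces on C$^*$-algebras}, J. Funct. Anal. \textbf{33} (1979).

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in KK-theory}, K-Theory \textbf{23} (2001).

\bibitem{EN} G. A. Elliott and Z. Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.

\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, and S. White, \emph{Regular simple nuclear C$^*$-algebras}, arXiv:2610.09390.

\bibitem{F} X. Fu, \emph{Stable rank one and Jiang--Su stability of tensor products}, arXiv:2612.35685.

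\bibitem{FL} X. Fu and H. Lin, \emph{Tracial approximation in simple C$^*$-algebras}, Canad. J. Math. \textbf{74} (2022).

\bibitem{HKW} I. Hirshberg, E. Kirchberg, and S. White, \emph{Decomposable approximations of nuclear C$^*$-algebras}, Adv. Math. \textbf{230} (2012).

\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\Z$-absorbing C$^*$-algebras}, J. Funct. Anal. \textbf{265} (2013).

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless C$^*$-algebra}, Amer. J. Math. \textbf{121} (1999).

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence C$^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. \textbf{695} (2014).

\bibitem{Lo} T. A. Loring, \emph{Lifting Solutions to Perturbing Problems in C$^*$-Algebras}, Fields Institute Monographs 8, 1997.

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\Z$-absorption of nuclear C$^*$-algebras}, Acta Math. \textbf{209} (2012).

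\bibitem{Mo} M. Moradi, \emph{A simple separable nuclear C$^*$-algebra not isomorphic to its opposite}, arXiv:2612.37334.

\bibitem{O1} OpenAI, \emph{Tracial projection methods and uniform property Gamma}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Radius of comparison equals half the mean dimension}, preprint, September 2026, github.com/openai/math.

\bibitem{Ro} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011).

\bibitem{R} M. R{\o}rdam, \emph{The stable and the real rank of $\Z$-absorbing C$^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{S} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. \textbf{759} (2020).

\bibitem{T1} A. S. Toms, \emph{On the classification problem for nuclear C$^*$-algebras}, Ann. of Math. (2) \textbf{167} (2008).

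\bibitem{T2} A. S. Toms, \emph{Flat dimension growth for C$^*$-algebras}, J. Funct. Anal. \textbf{238} (2006).

\bibitem{V} A. Vaccaro, \emph{Stable rank one, tracial local homogeneity and uniform property $\Gamma$}, arXiv:2604.24682.

\bibitem{W} W. Winter, \emph{Nuclear dimension and $\Z$-stability of pure C$^*$-algebras}, Invent. Math. \textbf{187} (2012).

\bibitem{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009).

\end{thebibliography}

\end{document}
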